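\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\R{{\mathbb R}}
\def\T{{\mathrm{\scriptscriptstyle T}}}
\def\mi{\mathrm i}
\def\TV{\mathrm{TV}}
\def\sgn{\mathrm{sgn}}
\newenvironment{prf}{\noindent\textbf{Proof.}}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{eg}{Example}
\newtheorem{rem}{Remark}

\begin{document}

\begin{center}
{\Large\sc Additive Regression with an Unknown Link:\\ Optimal Rates in Polynomial Time}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\paragraph{Abstract.}
Additive structure removes the curse of dimensionality from nonparametric regression, and convex penalized estimators attain the resulting rates. If the additive signal passes through an unknown link function, the minimax rate is still univariate, but the estimators known to attain it require non-convex optimization. We show that the curse returns for computable estimators, and we determine its size. For Lipschitz components and a link whose derivative has bounded variation, the minimax rate is $n^{-2/3}$ for any fixed number $d$ of active covariates. The optimal rate in polynomial time is $n^{-4/(4+d)+o(1)}$ for every $d\ge4$. The upper bound is unconditional. It is attained by a semidefinite program, for every design distribution and in the presence of many irrelevant covariates. The lower bound covers all polynom"ial-time estimators and assumes the standard hardness of sparse parity with noise. We also give lower bounds at every level of smoothness and for the uniform design. Under the same assumption, no polynomial-time training method attains the dimension-free rates proved for deep networks over compositional classes.

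\section{Introduction}

Let $(Y_i,X_i)$, $i=1,\ldots,n$, be independent and identically distributed, where $X_i\in[0,1]^p$ has distribution $Q$ and $Y_i=g^*(X_i)+\varepsilon_i$. We study the model
\begin{align}
g^*(x)=F\Big(\sum_{j\in S}g_j(x_j)\Big),\qquad |S|\le d, \label{model}
\end{align}
in which the link $F$, the components $g_j$ and the active set $S$ are unknown. The number $d$ is fixed, while $p$ may grow with $n$. The risk of an estimator is $E\|\hat g-g^*\|_Q^2$, where $\|f\|_Q^2=\int f^2\,dQ$.

With the identity link, (\ref{model}) is the sparse additive model. Stone (1985) showed that additive functions can be estimated at univariate rates. Tan \& Zhang (2017) attained such rates in high dimensions with one convex criterion, for Sobolev and bounded variation components. They also gave a slower rate that needs no compatibility condition. Later work made the approach adaptive (Yao \& Zhang 2020) and extended it to interactions (Yang \& Tan 2019; Ki et al.\ 2024). This line of work delivers two things together: a rate free of the dimension, and an estimator that can be computed.

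The first of these extends far beyond additivity. Horowitz \& Mammen (2007) proved that an unknown link costs nothing in the rate. Similar results hold for general compositions (Juditsky et al.\ 2009; Baraud \& Birg\'e 2014), and they underlie the statistical theory of deep networks (Schmidt-Hieber 2020; Kohler \& Langer 2021). All of them rely on a global search over a non-convex class. Whether computability also extends is a basic question about this theory (see Shamir 2020). We answer it for (\ref{model}), the simplest model in which it arises.

Say that an estimator \emph{attains the exponent} $\theta$ if its worst-case risk, over $g^*$ and over all designs $Q$, is $O(n^{-\theta})$. Let $\theta_{\rm poly}$ be the supremum of the exponents attained by polynomial-time estimators. The following summary is deduced from Theorems~\ref{thm-rate} and~\ref{thm-hard}.

\begin{pro}\label{pro-summary}
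Let $d\ge3$, let $p\ge d$ be at most polynomial in $n$, and let the noise be $N(0,1)$. Suppose that the components are H\"older of order $\beta\in(0,1]$ and that the link lies in the bounded variation class $\mathcal V^m$, $m\ge2$. Put $\gamma=m-1$ and
\begin{align*}
\theta^*=\frac{2\beta\gamma}{2\beta\gamma+\max(\gamma,\,d/2)} .
\end{align*}
(i) Without a limit on computation, the best exponent is $2\beta/(2\beta+1)$, whatever $d$ is.\\
(ii) A semidefinite program shows that $\theta_{\rm poly}\ge\min(\theta^*,1/2)$.\\
(iii) If sparse parity with noise is hard (Assumption~\ref{ass-hard}(i)), then $\theta_{\rm poly}\le\theta^*$.\\
Under that assumption, $\theta_{\rm poly}=\theta^*$ whenever $d\ge4\beta\gamma$ or $\beta\le1/2$.
\end{pro}

We comment on four aspects of this result.

First, the minimax rate is out of reach in polynomial time as soon as $d>2\gamma$, and the best available exponent tends to zero as $d$ grows. The model then behaves as if its dimension were $d/2$. For linear estimators, including kernel and smoothing spline ANOVA methods with fixed tuning, the corresponding dimension is at least $d$ (Proposition~\ref{pro-linear}).

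Second, the lower bound holds in fixed dimension. Hardness results for neural networks and single-index models (Daniely \& Vardi 2021; Song et al.\ 2021) let the dimension grow and do not identify a rate in $n$. Those for sparse linear regression (Zhang et al.\ 2014; Buhai et al.\ 2024) come from the search for the support. Here the support may be known, and the obstruction is a hidden tensor. The connection between noisy parities and tensor estimation is due to Barak \& Moitra (2016). Computational gaps for tensors with low-rank or latent structure appear in Zhang \& Xia (2018) and Lee \& Wang (2023). We show that such tensors sit inside a classical smoothness class, at the scale that determines the risk. We are not aware of an earlier computational lower bound on the rate in (\ref{model}).

Third, the upper bound needs no density, eigenvalue or compatibility condition. Its form follows the slow-rate oracle inequality of Tan \& Zhang (2017, Corollaries 1 and 4), with blocks of resolution levels in place of additive components. The proof combines the Fourier representation of Barron (1993), sparse grids (Bungartz \& Griebel 2004), and the max-norm of Srebro \& Shraibman (2005). To treat odd $d$ we adapt the spectral method for refuting semirandom parity systems (Abascal et al.\ 2021; Hsieh et al.\ 2023).

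Finally, a lower bound for (\ref{model}) passes to every larger class, including the compositional classes of Schmidt-Hieber (2020) that contain it. Theorem~\ref{thm-hard} covers all smoothness levels. If the link and the components have the same H\"older order $\alpha\ge1$, the rate $n^{-2\alpha/(2\alpha+1)}$ is unattainable in polynomial time whenever $d>2\alpha$. Three covariates suffice for Lipschitz functions, and five for twice differentiable ones.

Section~\ref{sec-classes} defines the functional classes. Section~\ref{sec-main} presents the estimator, the upper bounds and the lower bounds. Section~\ref{sec-disc} lists what remains open. Proofs and technical tools are in the Supplementary Material.

\section{Functional classes and entropies}\label{sec-classes}

\begin{eg}[H\"older classes]
For $\beta>0$ and $r=\lceil\beta\rceil-1$, let $\mathcal H^\beta$ consist of the functions $f$ whose derivatives of orders $0,\ldots,r$ are bounded by 1, and which satisfy $|f^{(r)}(t)-f^{(r)}(t')|\le|t-t'|^{\beta-r}$. Thus $\mathcal H^1$ is a Lipschitz ball.
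\end{eg}

\begin{eg}[Bounded variation classes]
For an integer $m\ge2$, let $\mathcal V^m$ consist of the functions $F$ such that $F^{(m-2)}$ is absolutely continuous and $\TV(F^{(m-1)})\le1$.
\end{eg}

Components are defined on $[0,1]$, so their sum lies in $[-d,d]$. Links are defined on $\R$ and are required to vanish outside $[-2d,2d]$. This is only a normalization, since a function on $[-d,d]$ has such an extension with a comparable norm. A class $\mathcal L$ of links is assigned two indices:
\begin{align*}
(\gamma,\kappa)=(m-1,\,0)\ \text{ if }\mathcal L=\mathcal V^m,\qquad
(\gamma,\kappa)=(\gamma,\,1/2)\ \text{ if }\mathcal L=\mathcal H^\gamma .
\end{align*}
Let $\mathcal M(\beta,\mathcal L)$ be the set of functions (\ref{model}) with $g_j\in\mathcal H^\beta$ and $F\in\mathcal L$.

We recall the known statistical benchmark. Let $\gamma\ge1$ and $\alpha=\min(\beta,\gamma)$. The links are uniformly Lipschitz. Hence $u$-nets for the link and the components give a $Cu$-net of $\mathcal M(\beta,\mathcal L)$ in the supremum norm, with entropy at most $Cu^{-1/\alpha}+d\log p$. Least squares over such a net has risk
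\begin{align}
O\big\{n^{-2\alpha/(2\alpha+1)}+(\log p)/n\big\} \label{minimax}
\end{align}
for every $Q$; compare Horowitz \& Mammen (2007) and Schmidt-Hieber (2020). For $\beta\le\gamma$ the first term cannot be improved, even with one component and a link that is linear on $[-1,1]$ (Stone 1982). The net is superpolynomially large in $n$.

\section{Main results}\label{sec-main}

A \emph{polynomial-time estimator} is a possibly randomized algorithm that runs in time polynomial in $(n,p)$ and returns a function that can be evaluated in polynomial time. The polynomial may depend on $d$ and on the classes. Real numbers are read to polynomially many binary digits.

Our estimator uses a norm on three-way arrays. For a matrix $T$, the max-norm $\|T\|_{\max}$ is the least $r$ such that $T_{ab}=\langle u_a,v_b\rangle$ for some vectors with $\|u_a\|^2\le r$ and $\|v_b\|^2\le r$. For an array $T=(T_{abc})$, let $T_c$ be the vector with entries $T_{abc}$, indexed by $(a,b)$. Define $\|T\|_\star$ as the least $r\ge0$ with the following two properties.
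\begin{itemize}
\item[(N1)] The matrix with rows $(a,c)$ and columns $b$, and the matrix with rows $a$ and columns $(b,c)$, both with entries $T_{abc}$, have max-norm at most $r$.
\item[(N2)] There is a symmetric matrix $\Gamma$, indexed by the pairs $(a,b)$, such that
\begin{align*}
\begin{pmatrix}\Gamma&T_c\\ T_c^\T&r\end{pmatrix}\succeq0\ \text{ for all }c,\qquad \|\tilde\Gamma\|_{\max}\le r,
\end{align*}
where $\tilde\Gamma_{(a,a'),(b,b')}=\Gamma_{(a,b),(a',b')}$.
\end{itemize}
The admissible triples $(T,\Gamma,r)$ form a convex cone that is invariant under $T\mapsto-T$. Moreover,
\begin{align}
\max_{a,b,c}|T_{abc}|\le\|T\|_\star,\qquad
\|x\otimes y\otimes z\|_\star\le\|x\|_\infty\|y\|_\infty\|z\|_\infty . \label{star}
\end{align}
The first inequality follows from (N1). For the second, rescale the three vectors to have supremum norm 1 and take $\Gamma=(x\otimes y)(x\otimes y)^\T$. Hence $\|\cdot\|_\star$ is a norm.

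For $t\in[0,1]$ and an integer $k\ge0$, let $[t]_k=2^{-k}\min(\lfloor2^kt\rfloor,2^k-1)$. A \emph{block} is a vector $k=(k_1,\ldots,k_p)$ of nonnegative integers with at most $d$ nonzero entries. Let $\mathcal G_k$ be the space of functions of $([x_1]_{k_1},\ldots,[x_p]_{k_p})$. Split the support of $k$ into three possibly empty sets $S_1,S_2,S_3$, and put $N_t=\prod_{j\in S_t}2^{k_j}$. Define
\begin{align}
D_k=\min_{S_1,S_2,S_3}\big\{\max(N_1,N_2)\sqrt{N_3}+N_3\big\}, \label{cost}
\end{align}
and fix a minimizing split. A function $f_k\in\mathcal G_k$ is then an $N_1\times N_2\times N_3$ array, which defines $\|f_k\|_\star$. For a balanced block, $D_k$ is about the square root of the dimension of $\mathcal G_k$.

Let $\mathcal K=\{k:D_k\le2n\}$. For $f=\sum_{k\in\mathcal K}f_k$ with $f_k\in\mathcal G_k$, define
\begin{align*}
R_n(f)=A\sum_{k\in\mathcal K}\lambda_{nk}\|f_k\|_\star,\qquad
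\lambda_{nk}=\sqrt{\log n}\,\Big\{\log n\,\sqrt{D_k/n}+\sqrt{\log(np)/n}\Big\}.
\end{align*}
The estimator $\hat g$ is any feasible point within $1/n$ of the minimum in
\begin{align}
\text{minimize}\quad \frac1n\sum_{i=1}^n\{Y_i-f(X_i)\}^2+R_n(f)
\quad\text{subject to}\quad\sum_{k\in\mathcal K}\|f_k\|_\star\le B . \label{est}
\end{align}
Here $A$ and $B$ are tuning constants, and the minimum is over all decompositions.

There are at most $\{1+p\log_2(2n)\}^d$ blocks in $\mathcal K$, and each array has at most $4n^2$ entries. The constraints defining $\|\cdot\|_{\max}$ and $\|\cdot\|_\star$ are semidefinite. So (\ref{est}) is a bounded, strictly feasible semidefinite program of polynomial size, and $\hat g$ is a polynomial-time estimator.

\subsection{Upper bounds}

Throughout, $n\ge3$ and $d\ge2$.

\begin{ass}[Sub-gaussian noises]\label{ass-noise}
$E(\varepsilon_i\mid X_i)=0$ and $E\exp(\varepsilon_i^2/\sigma^2)\le2$ for some $\sigma>0$.
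\end{ass}

The first result is an oracle inequality. It does not require model (\ref{model}).

\begin{thm}\label{thm-oracle}
Suppose that Assumption~\ref{ass-noise} holds and $\|g^*\|_\infty\le B$. There is a constant $A_0$, depending only on $d$, such that if $A\ge A_0(B+\sigma)$, then for every $Q$ and every $\bar g$ that is feasible in (\ref{est}),
\begin{align*}
E\|\hat g-g^*\|_Q^2\le\|\bar g-g^*\|_Q^2+R_n(\bar g)+C\{1+B(B+\sigma)\}\sqrt{\log n}\,/n ,
\end{align*}
where $C$ is a universal constant.
\end{thm}

\begin{thm}\label{thm-rate}
Suppose that Assumption~\ref{ass-noise} holds, $0<\beta\le1$ and $\gamma\ge1$. Let
\begin{align*}
\nu=\max\Big\{\frac{d+4\kappa\beta}{2\beta\gamma},\ \frac1\beta,\ 2\Big\}.
\end{align*}
There is a constant $B_0=B_0(\beta,\mathcal L,d)$ such that, if $B\ge B_0$ and $A\ge A_0(B+\sigma)$, then for every $Q$ and every $g^*\in\mathcal M(\beta,\mathcal L)$,
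\begin{align*}
E\|\hat g-g^*\|_Q^2\le C\Big\{(\log n)^{2d+2}\,n^{-2/(2+\nu)}+\sqrt{\log(n)\log(np)/n}\Big\}.
\end{align*}
The constant $C$ depends only on $(\beta,\mathcal L,d,\sigma,A,B)$.
\end{thm}

\begin{rem}
The estimator uses $\beta$ and $\mathcal L$ only through the requirement that $A$ and $B$ be large enough. The bound in Theorem~\ref{thm-oracle} is convex in $(g^*,\bar g)$. Hence Theorem~\ref{thm-rate} also holds for $g^*=\sum_qc_qg^*_q$, where $g_q^*\in\mathcal M(\beta,\mathcal L)$ and $\sum_q|c_q|\le1$. The terms may have different links and active sets. This covers an $L_1$ ball of additive models whose components are blocks of the form (\ref{model}).
\end{rem}

\subsection{Computational lower bounds}

A \emph{parity instance} with parameters $(J,M,\rho)$ consists of $M$ pairs $(I_t,b_t)$. The tuples $I_t$ are independent and uniform on $\{1,\ldots,J\}^d$. Under the null law, the $b_t$ are independent fair signs. Under the planted law, a uniform secret $s\in\{\pm1\}^{d\times J}$ is drawn, and
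\begin{align*}
b_t=e_t\,\chi_s(I_t),\qquad\chi_s(I)=\prod_{j=1}^ds_{j,I_j},
\end{align*}
where the $e_t$ are independent signs with mean $\rho$. Call a sequence of instances \emph{hard} if no randomized polynomial-time test between the two laws has both error probabilities tending to zero as $J\to\infty$.

\begin{ass}[Sparse parity with noise]\label{ass-hard}
Let $d\ge3$.\\
(i) For some constant $\rho\in(0,1)$ and every small $\zeta>0$, the instances with $M=\lfloor J^{d/2-\zeta}\rfloor$ are hard.\\
(ii) For every $a>0$ and every small $\zeta>0$, the instances with $\rho=J^{-a}$ and $M=\lfloor J^{d/2+2a-\zeta}\rfloor$ are hard.
\end{ass}

\begin{rem}
Part (i) is the standard assumption known as sparse LPN or noisy $d$-XOR. It goes back to Feige (2002) and Alekhnovich (2003), and is supported by sum-of-squares and statistical query lower bounds (Kothari et al.\ 2017; Feldman et al.\ 2018). The usual version has one pool of variables. It implies the version above: split the pool into $d$ parts, and keep the constant fraction of equations whose $j$th variable lies in the $j$th part for all $j$. Part (ii) places the threshold at $M\rho^2\approx J^{d/2}$ for small $\rho$ as well, as is conjectured for tensor PCA (Richard \& Montanari 2014). It is less standard, and is used only in Theorem~\ref{thm-unif}(ii).
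\end{rem}

\begin{thm}\label{thm-hard}
Suppose that Assumption~\ref{ass-hard}(i) holds, $p=d$ and $\varepsilon_i\sim N(0,1)$. Let $\beta>0$, and let $\mathcal L$ be $\mathcal V^m$ with $m\ge2$ or $\mathcal H^\gamma$ with $\gamma>0$. Then no polynomial-time estimator attains an exponent
\begin{align*}
\theta>\frac{2\beta\gamma}{2\beta\gamma+d/2}
\end{align*}
over $\mathcal M(\beta,\mathcal L)$. This remains true if the estimator is given the link and the design distribution.
\end{thm}

The designs in the proof of Theorem~\ref{thm-hard} have finite support. The next result shows that the phenomenon does not depend on irregular designs. It uses binary responses, which satisfy Assumption~\ref{ass-noise}.

\begin{thm}\label{thm-unif}
Let $p=d$, let $Q$ be uniform on $[0,1]^d$, and let $Y_i\in\{\pm1\}$. Let $\beta\ge1$ and $\gamma>0$. No polynomial-time estimator has worst-case risk $O(n^{-\theta})$ over $\mathcal M(\beta,\mathcal H^\gamma)$ in either of the following cases:\\
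(i) Assumption~\ref{ass-hard}(i) holds and $\theta>2\beta\gamma/(\beta\gamma+d/2)$;\\
(ii) Assumption~\ref{ass-hard}(ii) holds and $\theta>2\beta\gamma/(2\beta\gamma+d/2)$.
\end{thm}

For comparison we record an unconditional bound for estimators that are linear in $(Y_1,\ldots,Y_n)$, with weights depending on the covariates.

\begin{pro}\label{pro-linear}
With the classes and the noise of Theorem~\ref{thm-hard}, no linear estimator attains an exponent larger than $2\beta\gamma/(2\beta\gamma+d)$.
\end{pro}

Table~\ref{tab} collects the results for Lipschitz components.

\begin{table}[h]
\caption{Exponents for Lipschitz components and $d\ge4$}\label{tab}
\begin{center}
\begin{tabular}{ll|c|cc}\hline\hline
Link&Design&Minimax&\multicolumn{2}{c}{Polynomial time}\\
&&&attained&not exceeded\\ \hline
$\mathcal V^2$&arbitrary&$2/3$&$4/(d+4)$&$4/(d+4)$\\
Lipschitz&arbitrary&$2/3$&$4/(d+6)$&$4/(d+4)$\\
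Lipschitz&uniform&$2/3$&$4/(d+6)$&$4/(d+2)$\\ \hline
\end{tabular}
\end{center}
{\small Note: Logarithmic factors are ignored. The last column uses Assumption~\ref{ass-hard}(i) only. The last row is for binary responses.}
\end{table}

\section{Discussion}\label{sec-disc}

An unknown link is statistically free in additive regression, but it has a computational price that grows with the number of active covariates. We have found that price exactly for bounded variation links and components of order $\beta\le1$, whenever $\theta^*\le1/2$. The lower bounds are conditional on Assumption~\ref{ass-hard}. The estimator (\ref{est}) is meant to identify the rate, and is too large to be practical as it stands.

Three questions remain open. First, the bounds need not match when $\theta^*>1/2$, when $\beta>1$, or when the link is H\"older. In the last two cases they still show that the exponent is of order $1/d$ for large $d$, provided $\gamma\ge1$. Second, we do not know whether Theorem~\ref{thm-unif} follows from the same assumptions under Gaussian noise. Third, our hard instances use links that oscillate, so they say nothing about monotone links.

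\bigskip
\centerline{\bf\large References}
{\small
\begin{description}\setlength{\itemsep}{0pt}
\item Abascal, J., Guruswami, V., and Kothari, P.K. (2021) Strongly refuting all semi-random Boolean CSPs, {\em SODA}.
\item Alekhnovich, M. (2003) More on average case vs approximation complexity, {\em FOCS}.
\item Barak, B. and Moitra, A. (2016) Noisy tensor completion via the sum-of-squares hierarchy, {\em COLT}.
\item Baraud, Y. and Birg\'e, L. (2014) Estimating composite functions by model selection, {\em Annales de l'Institut Henri Poincar\'e (B)}, 50.
\item Barron, A.R. (1993) Universal approximation bounds for superpositions of a sigmoidal function, {\em IEEE Transactions on Information Theory}, 39.
\item Buhai, R.-D., Ding, J., and Tiegel, S. (2024) Computational-statistical gaps for improper learning in sparse linear regression, arXiv:2402.14103.
\item Bungartz, H.-J. and Griebel, M. (2004) Sparse grids, {\em Acta Numerica}, 13.
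\item Daniely, A. and Vardi, G. (2021) From local pseudorandom generators to hardness of learning, {\em COLT}.
\item Feige, U. (2002) Relations between average case complexity and approximation complexity, {\em STOC}.
\item Feldman, V., Perkins, W., and Vempala, S. (2018) On the complexity of random satisfiability problems with planted solutions, {\em SIAM Journal on Computing}, 47.
\item Horowitz, J.L. and Mammen, E. (2007) Rate-optimal estimation for a general class of nonparametric regression models with unknown link functions, {\em Annals of Statistics}, 35.
\item Hsieh, J.-T., Kothari, P.K., and Mohanty, S. (2023) A simple and sharper proof of the hypergraph Moore bound, {\em SODA}.
\item Juditsky, A.B., Lepski, O.V., and Tsybakov, A.B. (2009) Nonparametric estimation of composite functions, {\em Annals of Statistics}, 37.
\item Ki, D., Fang, B., and Guntuboyina, A. (2024) MARS via LASSO, {\em Annals of Statistics}, 52.
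\item Kohler, M. and Langer, S. (2021) On the rate of convergence of fully connected deep neural network regression estimates, {\em Annals of Statistics}, 49.
\item Kothari, P.K., Mori, R., O'Donnell, R., and Witmer, D. (2017) Sum of squares lower bounds for refuting any CSP, {\em STOC}.
\item Lee, C. and Wang, M. (2023) Statistical and computational rates in high rank tensor estimation, preprint.
\item Richard, E. and Montanari, A. (2014) A statistical model for tensor PCA, {\em NIPS}.
\item Schmidt-Hieber, J. (2020) Nonparametric regression using deep neural networks with ReLU activation function, {\em Annals of Statistics}, 48.
\item Shamir, O. (2020) Discussion of Schmidt-Hieber (2020), {\em Annals of Statistics}, 48.
\item Song, M.J., Zadik, I., and Bruna, J. (2021) On the cryptographic hardness of learning single periodic neurons, {\em NeurIPS}.
\item Srebro, N. and Shraibman, A. (2005) Rank, trace-norm and max-norm, {\em COLT}.
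\item Stone, C.J. (1982) Optimal global rates of convergence for nonparametric regression, {\em Annals of Statistics}, 10.
\item Stone, C.J. (1985) Additive regression and other nonparametric models, {\em Annals of Statistics}, 13.
\item Tan, Z. and Zhang, C.-H. (2017) Penalized estimation in additive regression with high-dimensional data, arXiv:1704.07229.
\item Yang, T. and Tan, Z. (2019) Hierarchical total variations and doubly penalized ANOVA modeling for multivariate nonparametric regression, arXiv:1906.06729.
\item Yao, Y. and Zhang, C.-H. (2020) Adaptive estimation in high-dimensional additive models with multi-resolution group Lasso, arXiv:2011.06765.
\item Zhang, A. and Xia, D. (2018) Tensor SVD: statistical and computational limits, {\em IEEE Transactions on Information Theory}, 64.
\item Zhang, Y., Wainwright, M.J., and Jordan, M.I. (2014) Lower bounds on the performance of polynomial-time algorithms for sparse linear regression, {\em COLT}.
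\end{description}}

\clearpage
\setcounter{section}{0}\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}
\begin{center}{\Large\sc Supplementary Material}\end{center}

\section{Proofs}

Below, $\xi_1,\xi_2,\ldots$ are independent fair signs, and $\|\cdot\|$ is the Euclidean or spectral norm. Lemmas~\ref{lem-groth}--\ref{lem-contr} are known results, stated in Section~\ref{sec-tools}.

\subsection{Proof of Theorem~\ref{thm-oracle}}

The main step is a Rademacher bound that holds for every placement of the design points.

\begin{lem}\label{lem-rad}
Consider arrays of size $N_1\times N_2\times J$, and let $N=\max(N_1,N_2)$. For any positions $(a_i,b_i,c_i)$, $i=1,\ldots,n$,
\begin{align*}
E\sup_{\|T\|_\star\le1}\sum_{i=1}^n\xi_iT_{a_ib_ic_i}\le C\log n\,\big\{n(N\sqrt J+J)\big\}^{1/2},
\end{align*}
where $C$ is universal.
\end{lem}

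\begin{prf}
The left side is at most $n$, so we may assume $N\sqrt J\le n$ and $J\le n$. Put $\Lambda=n/(N\sqrt J)$. Divide the indices $i$ into at most $2J$ groups, each with a common value of $c_i$ and at most $\lceil n/J\rceil\le2n/J$ members.

Call $i$ heavy if more than $\Lambda$ members of its group have the same value of $a$ as $i$. The heavy indices involve at most $n/\Lambda=N\sqrt J$ pairs $(a,c)$. By (N1) and Lemma~\ref{lem-groth}, their contribution is at most twice the maximum of $2^{N\sqrt J+N}$ Rademacher sums, each with at most $n$ terms. Its expectation is at most $C(nN\sqrt J)^{1/2}$. Among the remaining indices, treat in the same way those for which more than $\Lambda$ members of the group have the same value of $b$.

Discard both kinds of indices, and label the groups by $q$. Within a group, each value of $a$ and each value of $b$ now occurs at most $\Lambda$ times. Let $M_q=\sum_{i\in q}\xi_ie_{a_i}e_{b_i}^\T$, where the $e$'s are coordinate vectors. Let $m_q$ be $M_q$ written as a vector, and let $U(T)=\sum_qm_q^\T T_{c(q)}$ be the remaining sum. By (N2), $\Gamma\succeq T_cT_c^\T$ for all $c$. The Cauchy--Schwarz inequality gives
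\begin{align}
U(T)^2\le2J\sum_qm_q^\T\Gamma m_q\le2J\{n+\langle W,\tilde\Gamma\rangle\}, \label{cs}
\end{align}
where $W=\sum_qW_q$ and
\begin{align*}
W_q=\sum_{i\ne i'\in q}\xi_i\xi_{i'}E_{ii'},\qquad E_{ii'}=e_{(a_i,a_{i'})}e_{(b_i,b_{i'})}^\T .
\end{align*}
The term $n$ bounds the contribution of $i=i'$, because the entries of $\tilde\Gamma$ are at most 1 in absolute value.

Define the diagonal matrices
\begin{align*}
\Omega_1=\Lambda^2I+\sum_q\sum_{i\ne i'\in q}E_{ii'}E_{ii'}^\T,\qquad
\Omega_2=\Lambda^2I+\sum_q\sum_{i\ne i'\in q}E_{ii'}^\T E_{ii'} .
\end{align*}
Each has trace at most $\Lambda^2N^2+2n^2/J=3\Lambda^2N^2$. Let $Z_q=\Omega_1^{-1/2}W_q\Omega_2^{-1/2}$ and $Z=\sum_qZ_q$. Write $\tilde\Gamma=P_1P_2^\T$, where all rows of $P_1$ and $P_2$ have norm at most 1. Then
\begin{align}
\langle W,\tilde\Gamma\rangle\le\|Z\|\,\|\Omega_1^{1/2}P_1\|_F\,\|\Omega_2^{1/2}P_2\|_F\le3\Lambda^2N^2\|Z\| . \label{WG}
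\end{align}

The $Z_q$ are independent and centered. The products $\xi_i\xi_{i'}$, $i<i'$, are orthonormal, and $(E+E')(E+E')^\T\preceq2(EE^\T+E'E'^\T)$ for any matrices $E,E'$. Hence $\sum_qE(W_qW_q^\T)\preceq2\Omega_1$. Since $\Omega_2\succeq\Lambda^2I$, we get $\sum_qE(Z_qZ_q^\T)\preceq2\Lambda^{-2}I$. The same bound holds for $\sum_qE(Z_q^\T Z_q)$.

Next, $W_q=M_q\otimes M_q-\sum_{i\in q}E_{ii}$. The subtracted matrix has row and column sums at most $\Lambda$. So $\|Z_q\|\le\Lambda^{-2}(\|M_q\|^2+\Lambda)$. Lemma~\ref{lem-tropp}(i) gives $P(\|M_q\|\ge t)\le2Ne^{-t^2/(2\Lambda)}$. By a union bound, $E\max_q\|M_q\|^4\le C\Lambda^2\log^2n$. Lemma~\ref{lem-tropp}(ii) now yields $E\|Z\|\le C\Lambda^{-1}\log^2n$.

Combining this with (\ref{cs}) and (\ref{WG}),
\begin{align*}
E\sup_TU(T)^2\le C(nJ+J\Lambda N^2\log^2n)=C(nJ+nN\sqrt J\log^2n),
\end{align*}
which completes the proof.
\end{prf}

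\noindent\textbf{Proof of Theorem~\ref{thm-oracle}.}
Let $\ell_f=\{Y-f(X)\}^2$, and let $P$ and $P_n$ denote the population and sample means. All suprema below are over feasible decompositions. These satisfy $\|f\|_\infty\le B$ by (\ref{star}). The definition of $\hat g$ gives
\begin{align*}
P\ell_{\hat g}\le P_n\ell_{\bar g}+R_n(\bar g)+n^{-1}+\sup_f\{(P-P_n)\ell_f-R_n(f)\}.
\end{align*}
Since $P\ell_f=\|f-g^*\|_Q^2+E\varepsilon^2$, it suffices to bound the expectation of the supremum.

The map $t\mapsto(Y_i-t)^2$ is $L$-Lipschitz on $[-B,B]$, with $L=4B+2\max_i|\varepsilon_i|$. By symmetrization and Lemma~\ref{lem-contr}, that expectation is at most
\begin{align}
E\sup_f\Big\{\frac{2L}n\sum_i\xi_if(X_i)-R_n(f)\Big\}\le B\,E\max_{k\in\mathcal K}(2LV_k-A\lambda_{nk})_+ , \label{offset}
\end{align}
where $V_k=\sup\{n^{-1}\sum_i\xi_if_k(X_i):\|f_k\|_\star\le1\}\in[0,1]$.

Given the covariates, Lemma~\ref{lem-rad} bounds the mean of $V_k$ by $C\log n\sqrt{D_k/n}$. Changing one sign changes $V_k$ by at most $2/n$. Also $\log|\mathcal K|\le C_d\log(np)$. By the bounded differences inequality and a union bound, with probability at least $1-n^{-2}$,
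\begin{align*}
V_k\le C_d\lambda_{nk}/\sqrt{\log n}\quad\text{for all }k\in\mathcal K .
\end{align*}
By Assumption~\ref{ass-noise}, $L\le C(B+\sigma)\sqrt{\log n}$ with probability at least $1-n^{-2}$. When both events occur, the maximum in (\ref{offset}) is zero, provided $A_0$ is large enough. Otherwise it is at most $2L$. Since $EL^2\le C(B+\sigma)^2\log n$, the Cauchy--Schwarz inequality bounds (\ref{offset}) by $CB(B+\sigma)\sqrt{\log n}/n$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm-rate}}

Constants in this subsection depend only on $(\beta,\mathcal L,d)$, until the last paragraph. We first split the link by frequency. The Fourier transform is normalized so that $F(t)=\int\hat F(\omega)e^{\mi\omega t}d\omega$.

\begin{lem}\label{lem-link}
Every $F\in\mathcal L$ is a uniformly convergent sum $\sum_{\ell\ge0}F_\ell$ of real functions such that $\hat F_\ell$ vanishes outside $[-2^{\ell+1},2^{\ell+1}]$ and
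\begin{align*}
\|F_\ell\|_\infty\le C2^{-\gamma\ell},\qquad\|\hat F_\ell\|_{L_1}\le C2^{-(\gamma-\kappa)\ell}.
\end{align*}
\end{lem}

\begin{prf}
If $\mathcal L=\mathcal V^m$, integration by parts gives $|\hat F(\omega)|\le C(1+|\omega|)^{-m}$. Let $\hat F_\ell$ be the restriction of $\hat F$ to $2^\ell-1\le|\omega|<2^{\ell+1}-1$. Then $\|F_\ell\|_\infty\le\|\hat F_\ell\|_{L_1}\le C2^{-(m-1)\ell}$.

If $\mathcal L=\mathcal H^\gamma$, use the smooth Littlewood--Paley decomposition. Because $F$ has bounded support, its modulus of smoothness of order $\lceil\gamma\rceil$ at step $t$ is $O(t^\gamma)$ in both $L_\infty$ and $L_2$. So $F_\ell$ is $O(2^{-\gamma\ell})$ in both norms. The Cauchy--Schwarz inequality and Plancherel's identity give $\|\hat F_\ell\|_{L_1}\le C2^{\ell/2}\|F_\ell\|_{L_2}$.
\end{prf}

We next split by resolution. For a function $\phi$ on $[0,1]$, let $\Delta_0\phi(t)=\phi(0)$ and $\Delta_k\phi(t)=\phi([t]_k)-\phi([t]_{k-1})$ for $k\ge1$. For a block $k$ supported in $S$, apply $\Delta_{k_j}$ in each coordinate $j\in S$ to the function $F_\ell(\sum_{j\in S}g_j(x_j))$. Call the result $f_{\ell k}$. It belongs to $\mathcal G_k$. Put
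\begin{align*}
a_{\ell k}=\sum_{j\in S}(k_j-\ell/\beta)_+,\qquad u_{\ell k}=2^{-\gamma\ell-\beta a_{\ell k}} .
\end{align*}

\begin{lem}\label{lem-block}
For all $\ell\ge0$ and all $k$ supported in $S$,
\begin{align*}
\|f_{\ell k}\|_\infty\le Cu_{\ell k},\qquad
\|f_{\ell k}\|_\star\le C2^{\kappa\ell}u_{\ell k},\qquad
2^{2\kappa\ell}D_k\le2u_{\ell k}^{-\nu}.
\end{align*}
\end{lem}

\begin{prf}
For $k_j\ge1$, the values $g_j([x_j]_{k_j})$ and $g_j([x_j]_{k_j-1})$ differ by at most $2^{-\beta k_j}$. Let $H$ be a bounded function with spectrum in $[-2^{\ell+1},2^{\ell+1}]$. Bernstein's inequality says that $\|H'\|_\infty\le2^{\ell+1}\|H\|_\infty$. So the difference of the translates of $H$ by these two values has supremum norm at most
\begin{align*}
2\min(1,2^{\ell-\beta k_j})\|H\|_\infty=2\cdot2^{-\beta(k_j-\ell/\beta)_+}\|H\|_\infty ,
\end{align*}
and its spectrum lies in the same interval. For $k_j=0$ there is a single translate, and the same bound holds. Applying this once for each $j\in S$, starting from $H=F_\ell$, proves the first inequality.

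For the second, write
\begin{align*}
f_{\ell k}(x)={\rm Re}\int\hat F_\ell(\omega)\prod_{j\in S}\big(\Delta_{k_j}e^{\mi\omega g_j}\big)(x_j)\,d\omega .
\end{align*}
For $|\omega|\le2^{\ell+1}$, the $j$th factor has supremum norm at most $2\cdot2^{-\beta(k_j-\ell/\beta)_+}$. The product is a complex rank-one array for any split of the coordinates. The real part of a complex rank-one array is a sum of four real ones. Hence (\ref{star}) gives $\|f_{\ell k}\|_\star\le4\cdot2^d\,2^{-\beta a_{\ell k}}\|\hat F_\ell\|_{L_1}$, and Lemma~\ref{lem-link} applies.

For the third, choose a split in (\ref{cost}) with $|S_1|,|S_2|\le\lfloor d/2\rfloor$ and $|S_3|\le d-2\lfloor d/2\rfloor$. Each of the two terms in (\ref{cost}) is then at most $2^{\ell d/(2\beta)+a_{\ell k}}$. The claim follows from $\nu\gamma\ge d/(2\beta)+2\kappa$ and $\nu\beta\ge1$.
\end{prf}

If $u_{\ell k}\ge2^{-w}$, then $\ell\le w$ and $k_j\le w/\beta$ for all $j$, because $\gamma\ge1$. So there are at most $C(w+1)^{d+1}$ such pairs $(\ell,k)$. It follows that $\sum u_{\ell k}^{1/2}\le C$, and that for $0<\eta<1$,
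\begin{align}
\#\{(\ell,k):u_{\ell k}\ge\eta\}\le C\log^{d+1}(2/\eta),\qquad
\sum_{u_{\ell k}<\eta}u_{\ell k}\le C\eta\log^{d+1}(2/\eta). \label{count}
\end{align}
By telescoping and continuity, $g^*=\sum_{\ell,k}f_{\ell k}$, and the series converges absolutely and uniformly.

Take $\eta=n^{-1/(2+\nu)}$, and let $\bar g$ be the sum of the terms with $u_{\ell k}\ge\eta$. These terms have $D_k\le2\eta^{-\nu}\le2n$, so their blocks are in $\mathcal K$. Since $\kappa\le\gamma/2$, we have $2^{\kappa\ell}u_{\ell k}\le u_{\ell k}^{1/2}$. Therefore $\sum_{\ell,k}\|f_{\ell k}\|_\star\le B_0$ for a constant $B_0$. Thus $\bar g$ is feasible and $\|g^*\|_\infty\le B$.

By (\ref{count}), $\|\bar g-g^*\|_\infty^2\le C\eta^2(\log n)^{2d+2}$. Since $\nu\ge2$, each retained term satisfies
\begin{align*}
\|f_{\ell k}\|_\star\sqrt{D_k/n}\le Cu_{\ell k}^{1-\nu/2}n^{-1/2}\le C\eta^{1-\nu/2}n^{-1/2}=C\eta^2 .
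\end{align*}
Hence $R_n(\bar g)\le CA\{\eta^2(\log n)^{d+5/2}+\sqrt{\log(n)\log(np)/n}\}$. Theorem~\ref{thm-oracle} gives the result. \hfill$\Box$

\subsection{Proofs of Theorem~\ref{thm-hard} and Proposition~\ref{pro-linear}}

We use the following fact, obtained by interpolating between consecutive derivatives. If $0<\tau\le1$ and
\begin{align}
\|f^{(r)}\|_\infty\le\tau^{\beta-r}/2\quad\text{for }r=0,\ldots,\lceil\beta\rceil, \label{holder}
\end{align}
then $f\in\mathcal H^\beta$. When $\beta\ge1$, the condition for $r=0$ can be replaced by $\|f\|_\infty\le1$.

The first lemma embeds a parity in the model. For $I\in\{1,\ldots,J\}^d$, let $z_I$ be the point with coordinates $(I_j-1/2)/J$.

\begin{lem}\label{lem-embed}
For each $J$ there are a number $h=c_0J^{-\beta\gamma}$ and a link $F\in\mathcal L$ with the following property. For every secret $s$ there is $g_s\in\mathcal M(\beta,\mathcal L)$, with link $F$, such that $g_s(z_I)=h\chi_s(I)$ for all $I$. The constant $c_0>0$ does not depend on $J$.
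\end{lem}

\begin{prf}
Fix a smooth function $\psi$ supported in $(-1/2,1/2)$ with $\psi(0)=1$. Fix a smooth function $H$ supported in $[-2d,2d]$ with $H(d-2u)=(-1)^u$ for $u=0,\ldots,d$. Then $H(\sum_js_j)=\prod_js_j$ for any signs $s_1,\ldots,s_d$. With $\delta=cJ^{-\beta}$, put
\begin{align*}
g_j(t)=\delta\sum_{i=1}^Js_{j,i}\,\psi(Jt-i+1/2),\qquad F(t)=c'\delta^\gamma H(t/\delta).
\end{align*}
For small $c$ and $c'$, (\ref{holder}) gives $g_j\in\mathcal H^\beta$ and $F\in\mathcal H^\gamma$. If $\gamma=m-1$, then $\TV(F^{(m-1)})=c'\,\TV(H^{(m-1)})\le1$, so $F\in\mathcal V^m$. Take $h=c'\delta^\gamma$.
\end{prf}

The second lemma converts one noisy sign into many weak Gaussian observations. It is a variant of the rejection kernels of Ma \& Wu (2015) and Brennan et al.\ (2018). For an integer $L\ge0$, let $p_{\pm1}$ be the density of $L$ independent $N(\pm h,1)$ variables, and let $\bar p=(p_1+p_{-1})/2$. Let $\varphi(w)$ be $\rho^{-1}\tanh(h\sum_iw_i)$, truncated to $[-1,1]$. Given a sign $b$, draw $W'$ from $\bar p$. Return $W=W'$ with probability $\{1+b\varphi(W')\}/2$, and $W=-W'$ otherwise.

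\begin{lem}\label{lem-kernel}
Suppose that $h^2L\le\mu^2\le\rho/2$.\\
(i) If $Eb=\rho\chi$ with $\chi\in\{\pm1\}$, then the law of $W$ is within $2\exp\{-\rho^2/(8\mu^2)\}$ of $p_\chi$ in total variation.\\
(ii) If $Eb=0$, then $E(b\mid W)=\varphi(W)$ and $E|\varphi(W)|\le2\mu/\rho$.
\end{lem}

\begin{prf}
Since $\bar p$ is even and $\varphi$ is odd, the density of $W$ given $b$ is $\bar p(1+b\varphi)$. Also $p_\chi(w)=\bar p(w)\{1+\chi\tanh(h\sum_iw_i)\}$.

In case (i), $W$ has density $\bar p(1+\rho\chi\varphi)$. This equals $p_\chi$ on the set where $|h\sum_iw_i|\le\rho$. Under $p_\chi$, the variable $h\sum_iW_i$ is $N(\chi h^2L,h^2L)$. The Gaussian tail bound proves (i).

In case (ii), $W$ has density $\bar p$, and Bayes' rule gives the conditional mean. Finally, $E|\varphi(W)|\le\rho^{-1}E|h\sum_iW_i|\le(\mu+\mu^2)/\rho$.
\end{prf}

\noindent\textbf{Proof of Theorem~\ref{thm-hard}.}
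Suppose that a polynomial-time estimator attains an exponent $\theta$ above the stated value. Choose $0<\zeta<\min(1,\beta\gamma)$ so small that $\theta(d/2+2\beta\gamma-2\zeta)>2\beta\gamma$. Take a parity instance with $M=\lfloor J^{d/2-\zeta}\rfloor$, and set $n=\lfloor Mh^{-2}J^{-\zeta}\rfloor$. Then $n$ is polynomial in $J$, and $n^{-\theta}=o(h^2)$.

Let $Q$ be the distribution of $z_{I_t}$ when $t$ is uniform on $\{1,\ldots,M\}$. Draw $n$ such indices independently, and use the corresponding points as covariates. If index $t$ is drawn $L_t$ times, generate its $L_t$ responses from $b_t$ by the procedure above, independently over $t$. Run the estimator on this sample, supplying $F$ and $Q$ if required. Compute
\begin{align*}
\Phi=\frac1M\sum_{t=1}^Mb_t\,\sgn\,\hat g(z_{I_t}),
\end{align*}
where $\sgn\,0=1$, and declare the instance planted if $\Phi>\rho/2$. The test runs in polynomial time. Generating the random variables only to polynomially many digits changes the probabilities below by $o(1)$.

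The ratio $n/M$ grows as a power of $J$. By Chernoff's bound, with probability tending to one,
\begin{align*}
h^2\max_tL_t\le2h^2n/M\le\mu^2:=2J^{-\zeta}.
\end{align*}
We work on this event, which depends only on the drawn indices.

Consider the planted law, and condition on $s$ and the tuples. By Lemma~\ref{lem-kernel}(i), the simulated sample is within $2M\exp\{-\rho^2/(8\mu^2)\}+o(1)=o(1)$ in total variation of a genuine sample, with design $Q$, regression function $g_s$ and $N(0,1)$ noise. Markov's inequality therefore gives $\|\hat g-g_s\|_Q^2=o_p(h^2)$. The fraction of indices $t$ with $\sgn\,\hat g(z_{I_t})\ne\chi_s(I_t)$ is at most $\|\hat g-g_s\|_Q^2/h^2=o_p(1)$. Hence
\begin{align*}
\Phi=\frac1M\sum_te_t+o_p(1)=\rho+o_p(1).
\end{align*}

Consider the null law, and condition on the tuples, the drawn indices, the responses and the estimator's internal randomness. Then $\hat g$ is fixed. The $b_t$ are independent with means $\varphi(W_t)$, where $W_t$ is the vector of responses generated from $b_t$. By Lemma~\ref{lem-kernel}(ii), the conditional mean of $\Phi$ is at most $M^{-1}\sum_t|\varphi(W_t)|=o_p(1)$ in absolute value. Its conditional variance is at most $1/M$. Hence $\Phi=o_p(1)$.

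Both error probabilities tend to zero, which contradicts Assumption~\ref{ass-hard}(i). \hfill$\Box$

\medskip
\noindent\textbf{Proof of Proposition~\ref{pro-linear}.}
Let $Q$ be uniform on all $J^d$ points $z_I$, where $J=\lceil n^{1/(2\beta\gamma+d)}\rceil$. Then $h^2n/J^d\le C$. For a uniform secret, the values $g_s(z_I)$ are centered and uncorrelated, with variance $h^2$. The average risk of a linear estimator depends only on these moments. So it is at least the Bayes risk when the values are independent $N(0,h^2)$. At a point observed $L$ times, that risk is $h^2/(1+h^2L)$. By Jensen's inequality, its average is at least $h^2/(1+h^2n/J^d)\ge cn^{-2\beta\gamma/(2\beta\gamma+d)}$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm-unif}}

Under the uniform design, the covariates also fall between grid points. We need an embedding that is a combination of full parities at every $x$.

Index the secret by $i=0,\ldots,J-1$, cyclically. Fix a smooth function $\phi$ that equals 0 on $(-\infty,1/2]$ and 1 on $[1,\infty)$. Define
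\begin{align*}
\vartheta_j(t)=\pi1\{s_{j,0}=-1\}+\pi\sum_{i=0}^{J-1}1\{s_{j,i}\ne s_{j,i+1}\}\,\phi(Jt-i).
\end{align*}
For $t=(i+u)/J$ with $0\le u<1$, checking the two cases $s_{j,i+1}=\pm s_{j,i}$ shows that
\begin{align*}
e^{\mi\vartheta_j(t)}=\alpha_0(u)s_{j,i}+\alpha_1(u)s_{j,i+1},\qquad
\alpha_v(u)=\{1+(-1)^ve^{\mi\pi\phi(u)}\}/2 .
\end{align*}
Let $\delta=cJ^{-\beta}$ and $g_j=\delta\vartheta_j$. Let $F(t)=h\cos(t/\delta)\phi_0(t)$, where $h=c'\delta^\gamma$ and $\phi_0$ is a smooth cutoff equal to 1 on $[-d,d]$ and supported in $[-2d,2d]$. We have $\|\vartheta_j\|_\infty\le CJ$ and $\|\vartheta_j^{(r)}\|_\infty\le C_rJ^r$ for $r\ge1$. Since $\beta\ge1$, (\ref{holder}) gives $g_j\in\mathcal H^\beta$ and $F\in\mathcal H^\gamma$ for small $c$ and $c'$. At $x=(I+u)/J$ with $u\in[0,1)^d$, the regression function is
\begin{align}
g_s(x)=h\sum_{v\in\{0,1\}^d}w_v(u)\,\chi_s(I+v),\qquad
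w_v(u)={\rm Re}\prod_j\alpha_{v_j}(u_j)\in[-1,1]. \label{expand}
\end{align}
If $u\in[0,1/2]^d$, this reduces to $h\chi_s(I)$.

Fix a small $\zeta>0$. In case (i), let $a=0$ and let $\rho$ be the constant in the assumption. In case (ii), let $a=\beta\gamma-\zeta$ and $\rho=J^{-a}$. In both cases put $M=\lfloor J^{d/2+2a-\zeta}\rfloor$ and $\pi_0=2^dh/\rho=o(1)$. Set
\begin{align*}
n=\lfloor M/(4\pi_0)\rfloor\asymp J^{d/2+a+\beta\gamma-\zeta}.
\end{align*}
For $\theta$ as in the theorem and $\zeta$ small enough, $n^{-\theta}=o(h^2)$.

Generate each of $n$ observations as follows. With probability $1-\pi_0$, let $X$ be uniform and let $Y$ be a fair sign. With probability $\pi_0$, take an unused pair $(I_t,b_t)$, and draw $v\in\{0,1\}^d$ and $u\in[0,1)^d$ uniformly. Put $I=I_t-v$ modulo $J$ and $X=(I+u)/J$, and let $Y$ be a sign with mean $w_v(u)b_t$.

In the second branch, $(I,v,u)$ are independent and uniform. Under the planted law and given $s$, the observations are therefore independent, $X$ is uniform, and (\ref{expand}) gives
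\begin{align*}
E(Y\mid X)=\pi_02^{-d}\rho\sum_vw_v(u)\chi_s(I+v)=g_s(X).
\end{align*}
With probability tending to one, only the first half of the pairs is used. Stop and answer arbitrarily if more are needed.

Run the estimator. For each pair in the second half, draw $X_t'=(I_t+u_t)/J$ with $u_t$ uniform on $[0,1/2]^d$. Let $\Phi$ be the average of $b_t\,\sgn\,\hat g(X_t')$ over these pairs. Given $\hat g$ and $s$, the variance of $\Phi$ is at most $2/M=o(\rho^2)$.

Under the null law, $\Phi$ has conditional mean zero. Under the planted law, $g_s(X_t')=h\chi_s(I_t)$, and $X_t'$ has density at most $2^d$. So the conditional mean of $\Phi$ is at least
\begin{align*}
\rho\,\big\{1-2^{d+1}\|\hat g-g_s\|_Q^2/h^2\big\}.
\end{align*}
If the risk is $O(n^{-\theta})$, this is $\rho\{1-o_p(1)\}$. Comparing $\Phi$ with $\rho/2$ then contradicts the relevant part of Assumption~\ref{ass-hard}. \hfill$\Box$

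\subsection{Proof of Proposition~\ref{pro-summary}}

Part (i) is (\ref{minimax}) with $\alpha=\beta$, together with the lower bound stated after it. For part (ii), $\kappa=0$ gives $2/(2+\nu)=\min(\theta^*,1/2)$ in Theorem~\ref{thm-rate}, and $\log(np)=O(\log n)$. For part (iii), $\theta^*$ is the smaller of the minimax exponent and the exponent in Theorem~\ref{thm-hard}. That theorem extends to $p>d$ by appending constant covariates. Finally, $\theta^*\le1/2$ exactly when $d\ge4\beta\gamma$ or $\beta\le1/2$. \hfill$\Box$

\section{Technical tools}\label{sec-tools}

\begin{lem}[Grothendieck's inequality]\label{lem-groth}
For real matrices $W$ and $T$ of the same size,
\begin{align*}
\langle W,T\rangle\le2\|T\|_{\max}\max_{u,v}u^\T Wv,
\end{align*}
where $u$ and $v$ range over sign vectors.
\end{lem}

\begin{lem}[Tropp 2012, 2016]\label{lem-tropp}
Let $Z=\sum_qZ_q$ be a finite sum of independent centered $d_1\times d_2$ matrices. Put $v=\max\{\|\sum_qEZ_qZ_q^\T\|,\|\sum_qEZ_q^\T Z_q\|\}$.\\
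(i) If $Z_q=\xi_qB_q$ for fixed matrices $B_q$, then $P(\|Z\|\ge t)\le(d_1+d_2)e^{-t^2/(2v)}$.\\
(ii) In general, with $K=4\{1+2\lceil\log(d_1+d_2)\rceil\}$,
\begin{align*}
(E\|Z\|^2)^{1/2}\le\sqrt{Kv}+K\big(E\max_q\|Z_q\|^2\big)^{1/2}.
\end{align*}
\end{lem}

\begin{lem}[Contraction with an offset; Meir \& Zhang 2003]\label{lem-contr}
Let $c,a_1,\ldots,a_n$ be real functions on a set, and let each $\phi_i$ be $L$-Lipschitz on the range of $a_i$. Then
\begin{align*}
E\sup_f\Big\{c(f)+\sum_i\xi_i\phi_i(a_i(f))\Big\}\le E\sup_f\Big\{c(f)+L\sum_i\xi_ia_i(f)\Big\}.
\end{align*}
\end{lem}

\bigskip
\centerline{\bf\large References}
{\small
\begin{description}\setlength{\itemsep}{0pt}
\item Brennan, M., Bresler, G., and Huleihel, W. (2018) Reducibility and computational lower bounds for problems with planted sparse structure, {\em COLT}.
\item Ma, Z. and Wu, Y. (2015) Computational barriers in minimax submatrix detection, {\em Annals of Statistics}, 43.
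\item Meir, R. and Zhang, T. (2003) Generalization error bounds for Bayesian mixture algorithms, {\em Journal of Machine Learning Research}, 4.
\item Tropp, J.A. (2012) User-friendly tail bounds for sums of random matrices, {\em Foundations of Computational Mathematics}, 12.
\item Tropp, J.A. (2016) The expected norm of a sum of independent random matrices: an elementary approach, {\em High Dimensional Probability VII}.
\end{description}}

\end{document}
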